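\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Sp}{\mathbb S}
\newcommand{\CD}{\mathcal D}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title[The exterior Bernstein problem at the critical phase]
{The exterior Bernstein problem for special Lagrangian equations at the critical phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quadratic asymptotics for exterior solutions of the three dimensional special Lagrangian equation with critical phase, assuming only an upper bound $|x|^{2+\ve}$ along a sequence of spheres. We also construct a nonquadratic entire solution of polynomial growth. The growth threshold for the Bernstein property is therefore a finite power strictly greater than two. The first result rests on an estimate for the density at infinity of the gradient graph, and the second on the first eigenfunctions of a branched cover of the sphere. In every dimension, polynomial growth is shown to imply Euclidean volume growth.
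\end{abstract}

\maketitle

\section{Introduction}

This paper extends the three dimensional exterior Bernstein theorem of Li, Li and Yuan \cite{LLY20} to the critical phase, for solutions which are allowed to grow faster than quadratically.

\begin{theorem}\label{thm.main}
There is a universal constant $\ve>0$ with the following property. Let $\Omega$ be a bounded domain and let $u$ be a smooth solution of
\begin{equation}\label{eqn.SLE}
\sum_{i=1}^n\arctan\lambda_i(D^2u)=\Theta\quad\text{in}\quad\R^n\setminus\bar\Omega,
\end{equation}
with $n=3$ and $\Theta=\pi/2$. Suppose that
\begin{equation}\label{eqn.growth}
\liminf_{R\ra\infty}R^{-d}\max_{\p B_R}u<+\infty
\end{equation}
for $d=2+\ve$. Then there is a unique quadratic polynomial $Q$ such that
\begin{equation}\label{eqn.asym}
|D^k(u-Q)(x)|=O(|x|^{2-n-k})\quad\text{as }|x|\ra\infty,\quad k=0,1,2,\dots.
\end{equation}
If $u$ is an entire solution, then $u=Q$.
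\end{theorem}

The phase $-\pi/2$ is covered by changing the sign of $u$. One would like to replace \eqref{eqn.growth} by polynomial growth of any order. Our second result shows that this is impossible.

\begin{theorem}\label{thm.example}
There are a number $d\in(4,15)$, a nonzero function $v$ homogeneous of degree $d$ and real analytic on $\R^3\setminus\{0\}$, and a smooth solution $u$ of \eqref{eqn.SLE} with $\Theta=\pi/2$ on the whole of $\R^3$, such that
\[u(x)=v(x)+O(|x|^{4-d})\quad\text{as }|x|\ra\infty.\]
\end{theorem}

Equation \eqref{eqn.SLE} says that the graph of $Du$ is a special Lagrangian, hence volume minimizing, submanifold of $\C^n$ \cite{HL82}. The critical phase is $(n-2)\pi/2$. In dimension three the critical equation reads
\[\sigma_2(D^2u)=1,\qquad\Delta u>0.\]
Above the critical phase, entire solutions are quadratic \cite{Y06}, and exterior solutions satisfy \eqref{eqn.asym} for $n\geq3$ \cite{LLY20}. The journal version of \cite{LLY20} also treats semiconvex solutions, and finer expansions are given in \cite{HM25}.

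At the critical phase some hypothesis is needed, because of Warren's solution $(x_1^2+x_2^2-1)e^{x_3}+e^{-x_3}/4$ \cite{W16}, which grows exponentially. Recently C.~Li \cite{L26} constructed nonpolynomial entire critical solutions for all $n\geq4$. Her theorem does not assert a growth rate. On the positive side, Warren and Yuan \cite{WY09} proved that entire solutions of quadratic growth in $\R^3$ are quadratic, and the exterior version is noted in \cite{LLY20}. For $\sigma_2=1$ in general dimensions, entire admissible solutions are quadratic under semiconvexity \cite{SY22}, under quadratic growth \cite{LW26}, or under a positive quadratic lower bound \cite{HJ26}. We know of no earlier rigidity result allowing a power greater than two, and of no earlier nonquadratic solution in $\R^3$ with polynomial growth.

Quadratic growth is exactly what the interior Hessian estimate needs. With growth $|x|^{2+\ve}$, that estimate allows the Hessian to be exponentially large, and the rotation argument of \cite{Y06} is unavailable at the critical phase. So we count the sheets of the gradient graph instead. An upper bound for $Du$ forces $\log|x|$ to increase at a definite rate along every sheet, and this costs a definite amount of energy. The equation bounds the total energy by the divergence of a bounded vector field. Comparing the two, we find in Section \ref{sec.main} that the density at infinity is less than two. This implies \eqref{eqn.asym}, as shown in Section \ref{sec.density}.

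For Theorem \ref{thm.example} we use the classical fact that the Legendre transform of a solution of $\sigma_2=0$ in $\R^3$ is harmonic. In Section \ref{sec.example} we build a homogeneous harmonic gradient on a five-sheeted branched cover of $\R^3$ with octahedral symmetry, and invert it by means of Cheng's nodal argument \cite{C76}. The use of polyhedral symmetry to remove singular terms at branch points goes back to Taubes and Wu \cite{TWu20}. The solutions in \cite{L26} have the analogous symmetry and $2n-1$ sheets, although they are obtained differently, as limits of Dirichlet problems.

We add a few remarks. Regarded as a function on $\R^n$, the solution in Theorem \ref{thm.example} shows that the Liouville theorem of \cite{LW26} does not extend to polynomial growth for any $n\geq3$. Our $\ve$ comes from a compactness argument, and we do not determine the exact threshold exponent. For \eqref{eqn.SLE} with $n\geq4$ we prove less than Theorem \ref{thm.main}; see Section \ref{sec.FP}.

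\section{Density at infinity}\label{sec.density}

In this section and the next, $u$ solves \eqref{eqn.SLE} with $n\geq3$ and $\Theta=(n-2)\pi/2$. After replacing $u$ by $R_0^{-2}u(R_0x)$, we assume that it is a smooth solution on $\{|x|\geq1\}$. We order the eigenvalues as $\lambda_1\geq\dots\geq\lambda_n$ and write $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$. The following facts will be used.
\begin{enumerate}[\quad(1)]
\item (Admissibility; \cite[Lemma 2.1]{WdY14}, \cite[Lemma 2.2]{L26}.) We have $\lambda_{n-1}\geq|\lambda_n|$ and $D^2u\in\Gamma_{n-1}$. Also, if $A\in\Gamma_k$ and $B\geq A$, then $B\in\Gamma_k$ and $\sigma_k(B)\geq\sigma_k(A)$.
\item (Interior estimates; \cite{WY09,WY10,WdY14}.) A critical solution in $B_R(x_0)$ satisfies
\begin{equation}\label{eqn.gradient}
|Du(x_0)|\leq C(n)\Big(R^{-1}\osc_{B_R(x_0)}u+R\Big),
\end{equation}
and $|D^2u(x_0)|$ is bounded in terms of $n$ and $R^{-1}\sup_{B_R(x_0)}|Du|$.
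\item (Exterior theorems; \cite[Theorems 1.1 and 2.1]{LLY20}.) For $n\geq3$, a smooth exterior solution of \eqref{eqn.SLE} satisfies \eqref{eqn.asym} with a unique $Q$ if its phase is supercritical, or if its phase is critical and its Hessian is bounded.
\end{enumerate}

Let $M=\{z=(x,y):|x|\geq1,\ y=Du(x)\}$ and put
\[r=|x|,\qquad s=|z|,\qquad V=\sqrt{\det(I+(D^2u)^2)},\qquad dv=V\,dx.\]
Let $Z$ and $z^\perp$ be the tangential and normal parts of the position vector, and let $\nu$ be the conormal of $\p M$ pointing into $M$. Since $M$ is minimal, $\Div_MZ=n$. Hence $s^2$ is subharmonic on $M$, and
\begin{equation}\label{eqn.dm}
dm:=\Div_M(s^{-n}Z)\,dv=n|z^\perp|^2s^{-n-2}\,dv\geq0.
\end{equation}
Integrating the divergence of $(s^{-n}-\rho^{-n})Z$ over $\{s<\rho\}$ gives the monotonicity formula. It shows that the density at infinity
\[\CD=\lim_{\rho\ra\infty}\frac{\mathrm{vol}(M\cap\{s<\rho\})}{\omega_n\rho^n},\qquad\omega_n=|B_1|,\]
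exists, possibly infinite, and that
\begin{equation}\label{eqn.mono}
n\omega_n\CD=m(M)+\int_{\p M}s^{-n}z\cdot\nu.
\end{equation}
Monotonicity at distant points of $M$ gives $\CD>0$.

\begin{theorem}\label{thm.density}
If $n=3$ and $\CD<2$, then $u$ satisfies \eqref{eqn.asym}.
\end{theorem}

\subsection{Limit of the tangent planes}

The uniqueness of the tangent cone below is in the spirit of \cite{AA81}. We give a direct proof, using a refined Kato inequality as in \cite{SSY75}.

\begin{lemma}\label{lem.plane}
If $n=3$ and $\CD<2$, then there is a Lagrangian plane $P$ such that $T_zM\ra P$ as $|z|\ra\infty$, and $M$ is a graph over $P$ outside a compact set.
\end{lemma}

\begin{proof}
\emph{Step 1.} We show that every tangent cone at infinity is a plane of multiplicity one; see \cite{Si83} for the standard facts used. Given $\rho_j\ra\infty$, a subsequence of $M/\rho_j$ converges to a special Lagrangian integral cone $\mathcal C$ without boundary. The mass measures converge as well, since all these currents have the same calibration. Thus $\mathcal C$ has density $\CD$ at the origin and density at most $\CD$ everywhere.

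At a nonzero point of $\mathcal C$, a tangent cone is the product of a line and a two dimensional minimizing cone. The latter is a sum of planes, so the density is an integer, and therefore equals one. By Allard's regularity theorem, $\mathcal C$ is smooth and of multiplicity one away from the origin, and the convergence is smooth there.

As the sequence was arbitrary, $|z^\perp|/s\ra0$ at infinity. So for large $\rho_0$ the function $s$ has no critical point in $M\cap\{s\geq\rho_0\}$. This set is then a product $\Sigma\times[\rho_0,\infty)$, with $\Sigma$ diffeomorphic to the link of $\mathcal C$. For large $\rho_1$ we have, in $M$,
\[\{s\geq\rho_1\}\subset\{r\geq\rho_0\}\subset\{s\geq\rho_0\}.\]
The composite inclusion is a homotopy equivalence, and the middle set is connected and simply connected. Hence $\Sigma$ is a sphere. A special Lagrangian cone in $\C^3$ whose link is a sphere is a plane \cite{H04}. In particular, the second fundamental form $A$ of $M$ satisfies $s|A|\ra0$.

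\medskip
\emph{Step 2.} The cubic form $h=\langle A(\cdot,\cdot),J\cdot\rangle$ is symmetric and trace free, and $\nabla h$ is symmetric by the Codazzi equation. At a point where $h\neq0$, the equality $|\nabla|h||=|\nabla h|\neq0$ would give $\nabla h=e\otimes h$ for a nonzero vector $e$. Symmetry would then make $h$ a multiple of $e\otimes e\otimes e$, which is not trace free. By compactness there is a universal $\kappa\in(0,1)$ with $|\nabla|A||^2\leq\kappa|\nabla A|^2$.

Fix $p\in(0,1)$ with $p\geq2-1/\kappa$. Simons' inequality $\frac12\Delta_M|A|^2\geq|\nabla A|^2-C|A|^4$ shows that $f=|A|^p$ satisfies
\[\Delta_Mf+C|A|^2f\geq0\quad\text{where }f>0.\]
For $0<\gamma<1$ we have $\Delta_Ms^{-\gamma}\leq-\gamma(1-\gamma)s^{-\gamma-2}$. Fix $\gamma\in(p,1)$. Since $s|A|\ra0$, there is $\rho_2$ such that every function $\varphi=Ks^{-\gamma}+\eta s^{-p}$ with $K,\eta>0$ satisfies $\Delta_M\varphi+C|A|^2\varphi<0$ in $\{s\geq\rho_2\}$. So $f/\varphi$ has no positive interior maximum there, and it tends to zero at infinity. Choosing $K$ so that $f\leq Ks^{-\gamma}$ on $\{s=\rho_2\}$ and letting $\eta\ra0$, we obtain
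\[|A|\leq Cs^{-\gamma/p},\qquad\gamma/p>1.\]

By Step 1, the sets $M\cap\{\rho\leq s\leq4\rho\}$ are connected, with intrinsic diameter $O(\rho)$. The tangent plane therefore oscillates on them by $O(\rho^{1-\gamma/p})$, and so it converges to a plane $P$. Every tangent cone is then $P$. For large $\rho$ each of these sets is a single graph over $P$, and the graphs fit together.
\end{proof}

\subsection{Asymptotics of the potential}

\begin{proof}[Proof of Theorem \ref{thm.density}]
Take a unitary map sending $P$ to $\{y=x\}$. It carries the end of $M$ to a minimal Lagrangian graph over the exterior of a ball. That domain is simply connected, so this is the graph of $D\tilde u$ for a function $\tilde u$ with $D^2\tilde u\ra I$. Its phase is constant, hence equal to the supercritical value $3\pi/4$. By fact (3), $D\tilde u(x)-x$ is bounded. In other words, $M$ lies within bounded distance of $P$.

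We finish with the strip argument of \cite{LLY20}. The $x$-projection of $M$ is the exterior of a ball, so the $x$-projection of $P$ cannot be a proper subspace. Thus $P$ is the graph of a symmetric matrix, and $D^2u$ converges to that matrix. In particular $D^2u$ is bounded, and fact (3) applies to $u$.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}\label{sec.main}

Set
\[L(t)=\max_{1\leq r\leq t}s,\qquad N=\frac xr,\qquad W=\frac ys.\]
The function $L$ is nondecreasing, and $L(t)\geq t$. The first two lemmas hold for all $n\geq3$.

\begin{lemma}\label{lem.growth}
If \eqref{eqn.growth} holds for some $d\geq2$, then there are $K\geq1$ and $R_j\ra\infty$ such that
\begin{equation}\label{eqn.L}
L(R_j)\leq KR_j^\beta,\qquad\beta=d-1.
\end{equation}
\end{lemma}

\begin{proof}
Let $R$ be a large radius with $u\leq H:=CR^d$ on $\p B_R$. We have $\Delta u\geq\lambda_1\geq\tan(\Theta/n)$. Hence $u\leq H$ for $1\leq r\leq R$. Also the spherical means of $u$ tend to $+\infty$, so $u\geq0$ somewhere on $\p B_{R/2}$.

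We compare with the fundamental solution, as in \cite{TW99}. For $R/4\leq|x_0|\leq3R/4$ let
\[\varphi(x)=u(x_0)+(H-u(x_0))\big(8|x-x_0|/R\big)^{\frac{n-2}{n-1}}.\]
Then $\sigma_{n-1}(D^2\varphi)=0$ away from $x_0$. By fact (1), $u-\varphi$ has no interior maximum in $B_{R/8}(x_0)\setminus\{x_0\}$, so $u\leq\varphi$ there. This gives
\[H-u(x_0)\leq C(H-u(x))\quad\text{for }|x-x_0|\leq R/16.\]
A chain of balls yields $|u|\leq CH$ for $R/4\leq r\leq3R/4$. By \eqref{eqn.gradient}, $s\leq CR^{d-1}$ on $\{r=R/2\}$. Since $s^2$ is subharmonic on $M$, we get $L(R/2)\leq CR^{d-1}$.
\end{proof}

\subsection{The radial energy}

We regard $Z$ as a derivation on $M$, and estimate from both sides the quantity
\[E(R)=\int_{M\cap\{r<R\}}(Z\log r)^2s^{-n}\,dv.\]

\begin{lemma}\label{lem.lower}
If \eqref{eqn.L} holds, then
\[\liminf_{j\ra\infty}\frac{E(R_j)}{\log R_j}\geq\frac{n\omega_n\CD}{\beta}.\]
Here $\CD$ is not assumed finite.
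\end{lemma}

\begin{proof}
Write $R=R_j$. On $M\cap\{r\leq R\}$ define
\[q=\frac{\log(R/r)}{\log(eKR^\beta/s)},\qquad\Psi=q\log(R/r).\]
The denominator of $q$ is at least one, so $\Psi\geq q^2$. Since $Z\log s=1-|z^\perp|^2/s^2$,
\[Z\Psi=-2q\,Z\log r+q^2-q^2|z^\perp|^2/s^2.\]
Therefore
\[(Z\log r)^2\geq2q\,Z\log r-q^2=-Z\Psi-q^2|z^\perp|^2/s^2.\]
Multiply by $s^{-n}$ and integrate by parts, using \eqref{eqn.dm} and $\Psi=0$ on $\{r=R\}$. The result is
\[E(R)\geq\int_{\{r<R\}}\Big(\Psi-\frac{q^2}n\Big)dm+\int_{\p M}\Psi s^{-n}z\cdot\nu.\]
The first integrand is nonnegative. As $j\ra\infty$, $q\ra1/\beta$ and $\Psi/\log R\ra1/\beta$, uniformly on compact sets. Fatou's lemma and \eqref{eqn.mono} complete the proof.
\end{proof}

For the upper bound, diagonalize $D^2u$ at a point, and let $\fc_i,\fs_i$ be the cosine and sine of $\arctan\lambda_i$. The vectors $(\fc_ie_i,\fs_ie_i)$ and $(-\fs_ie_i,\fc_ie_i)$ are orthonormal bases of the tangent and normal spaces. In these bases $Z$ and $z^\perp$ have components
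\[a_i=\fc_ix_i+\fs_iy_i,\qquad b_i=\fc_i(y_i-\lambda_ix_i).\]
Thus $(Z\log r)^2=r^{-4}(\sum\fc_ia_ix_i)^2\leq r^{-2}\sum\fc_i^2a_i^2$, and $a_i^2\leq x_i^2+y_i^2$. With the quadratic form $F=V(I+(D^2u)^2)^{-1}$, we obtain
\begin{equation}\label{eqn.E}
E(R)\leq\int_{1<r<R}\frac{F(x,x)+F(y,y)}{r^2s^n}\,dx.
\end{equation}

\begin{lemma}\label{lem.upper}
If $n=3$ and \eqref{eqn.L} holds, then
\begin{equation}\label{eqn.key}
\frac{\CD}{\beta}\leq2-\limsup_{j\ra\infty}\frac1{4\pi\log R_j}\int_{1<r<R_j}|W-N|^2\,\frac{dx}{r^3}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} The three angles add up to $\pi/2$, so
\[V\fc_1^2=\frac{\fc_1}{\fc_2\fc_3}=\frac{\fs_2\fc_3+\fc_2\fs_3}{\fc_2\fc_3}=\lambda_2+\lambda_3,\]
and likewise for the other indices. Hence $F=(\Delta u)I-D^2u$. Using $Ds=(x+D^2u\,y)/s$, we compute the Euclidean divergence of $W$:
\begin{equation}\label{eqn.divW}
s^3\Div W=r^2\Delta u+F(y,y)-x\cdot y.
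\end{equation}
Since $|W|\leq1$, integration by parts gives
\begin{equation}\label{eqn.intW}
\int_{1<r<R}\frac{\Div W}{r^2}\,dx\leq8\pi+2\int_{1<r<R}W\cdot N\,\frac{dx}{r^3}.
\end{equation}
Now $F(x,x)\leq2r^2\Delta u$, because $|\lambda_3|\leq\lambda_1\leq\Delta u$. Also $|x\cdot y|\leq s^3/r$. From \eqref{eqn.E}--\eqref{eqn.intW} we get $E(R)\leq16\pi+24\pi\log R$. By Lemma \ref{lem.lower} and \eqref{eqn.mono}, both $\CD$ and $m(M)$ are finite.

\medskip
\emph{Step 2.} To obtain the constant in \eqref{eqn.key}, rewrite \eqref{eqn.divW} as
\[F(x,x)+F(y,y)=s^3\Div W+\sum_ix_i(y_i-\lambda_ix_i).\]
The term with $i=1$ is at most $rs$, as $\lambda_1>0$. The other two terms equal $x_ib_i/\fc_i$. Since $\fc_1\leq\fc_2\leq\fc_3\leq1$, we have $\fc_i^{-2}\leq V$ for $i=2,3$, so their sum is at most $r|z^\perp|V^{1/2}$. Using $r^2/s^2=1-|W|^2$, we find
\[\frac{F(x,x)+F(y,y)}{r^2s^3}\leq\frac{\Div W}{r^2}+\frac{1-|W|^2}{r^3}+\frac{|z^\perp|V^{1/2}}{rs^3}.\]
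By the Cauchy--Schwarz inequality, the integral of the last term over $\{1<r<R\}$ is at most
\[\Big(\int_M\frac{|z^\perp|^2}{s^5}\,dv\Big)^{1/2}\Big(\int_{1<r<R}\frac{dx}{r^2s}\Big)^{1/2}=O\big(\sqrt{\log R}\big).\]
Finally, $2W\cdot N+1-|W|^2=2-|W-N|^2$. So \eqref{eqn.E} and \eqref{eqn.intW} give
\[E(R)\leq8\pi\log R-\int_{1<r<R}|W-N|^2\,\frac{dx}{r^3}+O\big(\sqrt{\log R}\big),\]
and Lemma \ref{lem.lower} yields \eqref{eqn.key}.
\end{proof}

\subsection{A definite gain}

For $\beta$ near one, the bound $\CD\leq2\beta$ just misses the hypothesis of Theorem \ref{thm.density}. The last term of \eqref{eqn.key} makes up the difference.

\begin{lemma}\label{lem.gain}
Let $n=3$. There is a universal $\delta_0\in(0,1)$ such that, whenever $t\geq L(1)/\delta_0$ and $L(4t)\leq4^4L(t)$,
\[\int_{1<r<4t}|W-N|^2\,dx\geq\delta_0t^3.\]
\end{lemma}

\begin{proof}
Otherwise the statement fails with $\delta_0=1/k$ for some solutions $u_k$ and radii $t_k$, $k\geq2$. Let $\ell_k=L_k(t_k)$ and
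\[v_k(x)=\frac{u_k(t_kx)-u_k(t_ke_1)}{t_k\ell_k},\qquad1/t_k\leq|x|\leq4.\]
Evaluating $s$ and $W$ for $u_k$ at $t_kx$, we have
\[Dv_k=(s/\ell_k)W,\qquad s/\ell_k\leq4^4,\qquad W\ra N\ \text{in }L^2_{\rm loc}(B_4\setminus\{0\}).\]
So a subsequence converges, locally uniformly in $\bar B_4\setminus\{0\}$, to a Lipschitz function $v$ on $\bar B_4$ which is radial and nondecreasing in $|x|$. Moreover $1-|W|^2\geq(4^{-4}|x|t_k/\ell_k)^2$, which forces $t_k/\ell_k\ra0$. Hence
\begin{equation}\label{eqn.deg}
\sigma_2(D^2v_k)=(t_k/\ell_k)^2\ra0.
\end{equation}

Since $s^2$ is subharmonic and $\ell_k\geq t_k>L_k(1)$, the value $\ell_k$ is attained on $\{r=t_k\}$. Therefore $\max_{\p B_1}|Dv_k|\ra1$. Applying \eqref{eqn.gradient} in balls of radius $t_k/2$ centered on that sphere, we see that $v$ is not constant.

Choose $b>0$ so small that $v-b|x|^{3/4}$ is larger on $\p B_4$ than at the origin. As $v$ is Lipschitz, this function takes smaller values near the origin than at the origin. Its minimum over $\bar B_4$ is thus attained only on a compact subset of $B_4\setminus\{0\}$. So for large $k$, $v_k-b|x|^{3/4}$ has an interior local minimum in $B_4\setminus\{0\}$. The Hessian of $|x|^{3/4}$ lies in $\Gamma_2$, with $\sigma_2=\frac9{32}|x|^{-5/2}$. At the minimum point fact (1) gives $\sigma_2(D^2v_k)\geq\frac9{32}4^{-5/2}b^2$, contrary to \eqref{eqn.deg}.
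\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm.main}}]
Put $\delta=\delta_0/(528\pi\log4)$ and $\ve=\delta/2$. By Lemma \ref{lem.growth}, \eqref{eqn.L} holds with $\beta=1+\ve<2$. Let $R=R_j$ be large and let $J=\lfloor\log_4R\rfloor$. Then
\[\prod_{i=0}^{J-1}\frac{L(4^{i+1})}{L(4^i)}\leq L(R)\leq4^{2J}.\]
Every factor is at least one, so at most $J/2$ of them exceed $4^4$. Lemma \ref{lem.gain} therefore applies to at least $J/2-O(1)$ of the radii $t=4^i$, $0\leq i<J$. Since $\sum_{4^{i+1}>r}4^{-3i}\leq66r^{-3}$, summation gives
\[\int_{1<r<R}|W-N|^2\,\frac{dx}{r^3}\geq\frac{\delta_0J}{132}-O(1)=4\pi\delta\log R-O(1).\]
By \eqref{eqn.key}, $\CD\leq(1+\delta/2)(2-\delta)<2$. Theorem \ref{thm.density} now gives \eqref{eqn.asym}. The polynomial $Q$ is unique because $u-Q$ tends to zero. It solves the same equation as $u$, so for entire $u$ the maximum principle gives $u=Q$.
\end{proof}

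\section{Proof of Theorem \ref{thm.example}}\label{sec.example}

Let $G$ be the group of signed permutations of the coordinates of $\R^3$. Identify $\Sp^2$ with the Riemann sphere so that the points $\pm e_i$ become $0,\infty,\pm1,\pm\sqrt{-1}$. We use the classical octahedral map (cf.\ \cite{DM89})
\[g(\zeta)=\frac{\zeta^5-5\zeta}{1-5\zeta^4},\qquad g'(\zeta)=-\frac{5(\zeta^8+14\zeta^4+1)}{(1-5\zeta^4)^2}.\]
Direct substitution shows that $g$ commutes with $\zeta\mapsto\sqrt{-1}\,\zeta$, $\zeta\mapsto\bar\zeta$ and $\zeta\mapsto(1+\zeta)/(1-\zeta)$, which generate $G$. Thus $g:\Sp^2\ra\Sp^2$ is conformal, $G$-equivariant and of degree five. It has eight critical points, all simple. They form an invariant set, so they are the points $(\pm1,\pm1,\pm1)/\sqrt3$.

The pullback under $g$ of the round metric is $w$ times the round metric. Here $w\geq0$ is analytic and $G$-invariant, vanishes only at the critical points, and has integral $20\pi$. With $\tau=|\zeta|^2$,
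\[\sqrt w=\frac{5|\zeta^8+14\zeta^4+1|}{1+24\tau-24\tau^2+24\tau^3+\tau^4-10\,\mathrm{Re}\,\zeta^4}\leq5,\]
because the denominator is at least $1+14\tau^2+\tau^4$.

\subsection{First eigenfunctions}

Let $\Lambda$ be the first positive eigenvalue of
\[-\Delta_{\Sp^2}f=\Lambda wf,\]
and let $\mathcal E$ be its eigenspace, which consists of analytic functions. The coordinate functions have $w$-mean zero. Using them as test functions, as Hersch does \cite{He70}, we get $20\pi\Lambda\leq8\pi$. On the other hand, $w\leq25$ and the Poincar\'e inequality on $\Sp^2$ give $\Lambda\geq2/25$. Define $\alpha>0$ and $d$ by
\[\alpha(\alpha+1)=\Lambda,\qquad d=1+1/\alpha.\]
Since $15/196<2/25\leq\Lambda\leq2/5<4/9$, we have $1/14<\alpha<1/3$, that is, $4<d<15$.

\begin{lemma}\label{lem.eigen}
There is a $G$-equivariant map $X:\Sp^2\ra\R^3\setminus\{0\}$ with components in $\mathcal E$ such that $X/|X|$ is a diffeomorphism of $\Sp^2$.
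\end{lemma}

\begin{proof}
\emph{Step 1.} We recall Cheng's argument \cite{C76}. By Courant's theorem, a nonzero $f\in\mathcal E$ has exactly two nodal domains. If $f$ and $df$ vanished at the same point, at least four sectors of alternating sign would meet there. Two positive sectors could be joined inside $\{f>0\}$, producing a Jordan curve that separates two negative sectors. This is impossible. Hence for every $p\in\Sp^2$
\begin{equation}\label{eqn.jet}
\mathcal E\ni f\longmapsto(f(p),df_p)\quad\text{is injective}.
\end{equation}
In particular $\dim\mathcal E\leq3$, and the nodal set of a nonzero $f\in\mathcal E$ is a single smooth closed curve.

\medskip
\emph{Step 2.} The three coordinate reflections commute, so some nonzero $f\in\mathcal E$ is even or odd in each variable. If $f$ were odd in two variables, it would violate \eqref{eqn.jet} on the third axis. Suppose it is even in all three. Then $df=0$ at $\pm e_3$, and we may assume $f(e_3)=f(-e_3)>0$. The half turn about $e_3$ would map the closed disc $\{f\leq0\}$ to itself without a fixed point, contradicting Brouwer's theorem.

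So $f$ is odd in exactly one variable. After a permutation and a change of sign, we obtain $X_1\in\mathcal E$ which is odd in $x_1$, even in $x_2$ and $x_3$, and positive for $x_1>0$. Define $X_2$ and $X_3$ from $X_1$ by transposing variables. The three functions have different parities, so they form a basis of $\mathcal E$. Then $X_1$ is determined up to a factor by its parities, and being positive for $x_1>0$, it is symmetric in $x_2,x_3$. Thus $X=(X_1,X_2,X_3)$ is equivariant.

By \eqref{eqn.jet}, $X$ and its two partial derivatives are linearly independent at every point. So $X/|X|$ is a local diffeomorphism of $\Sp^2$, and hence a diffeomorphism.
\end{proof}

\subsection{A homogeneous solution of the degenerate equation}

\begin{lemma}\label{lem.v}
There is $v\in C^2(\R^3)$, homogeneous of degree $d$ and analytic away from the origin, such that
\[\sigma_2(D^2v)=0,\qquad\Delta v>0,\qquad Dv\neq0\quad\text{in }\R^3\setminus\{0\}.\]
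On the eight rays through $(\pm1,\pm1,\pm1)$ we have $D^2v=(\Delta v)N\otimes N$, where $N=x/|x|$. Off these rays, $\det D^2v<0$.
\end{lemma}

\begin{proof}
\emph{Step 1.} For $(\omega,t)\in\Sp^2\times(0,\infty)$ put
\[x=t^\alpha X(\omega),\qquad y=t\,g(\omega).\]
By Lemma \ref{lem.eigen}, $x$ is an analytic diffeomorphism onto $\R^3\setminus\{0\}$. Away from the critical points of $g$, $y$ is a local coordinate system, and
\begin{equation}\label{eqn.Lap}
\Delta_y\big(t^\gamma f(\omega)\big)=t^{\gamma-2}\big(\gamma(\gamma+1)f+w^{-1}\Delta_{\Sp^2}f\big).
\end{equation}
So $x$ is a harmonic function of $y$. The entries of $H=\p x/\p y$ are then harmonic in $y$ and homogeneous of degree $\alpha-1$ in $t$.

\medskip
\emph{Step 2.} We claim that $\tr H$ and $H-H^T$ are bounded on $\{t=1\}$. Let $p$ be a critical point. Write $\R^3=\C\oplus\R p$, and use the orthogonal projection $\xi\in\C$ as a coordinate on $\Sp^2$ near $p$. We may choose the identification so that the stabilizer of $p$ is generated by $\xi\mapsto e^{2\pi\sqrt{-1}/3}\xi$ and $\xi\mapsto\bar\xi$.

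Linear maps of $\C$ commuting with this group are real multiples of $\xi$, and quadratic ones are real multiples of $\bar\xi^2$. There is no nonzero invariant linear form. Hence
\[X=(a\xi,b)+O(|\xi|^2),\qquad g=(c\bar\xi^2,\pm1)+O(|\xi|^3),\]
with real $a,b,c$. Here $c\neq0$, since the critical point is simple.

Let $B$ be the differential of $\xi\mapsto c\bar\xi^2$. It is complex antilinear. So $B^{-1}$ is a symmetric trace free $2\times2$ matrix, of size $O(|\xi|^{-1})$. At $t=1$,
\[\frac{\p x}{\p(\xi,t)}=\diag(aI,\alpha b)+O(|\xi|),\qquad\frac{\p y}{\p(\xi,t)}=\diag(B,\pm1)+O(|\xi|^2).\]
The inverse of the second matrix is $\diag(B^{-1},0)+O(1)$. Therefore $H=\diag(aB^{-1},0)+O(1)$, which proves the claim.

\medskip
\emph{Step 3.} Let $f$ be $\tr H$ or an entry of $H-H^T$, restricted to $t=1$. By \eqref{eqn.Lap},
\[\Delta_{\Sp^2}f=\alpha(1-\alpha)wf\]
away from eight points. Since $f$ is bounded, these singularities are removable. Multiplying by $f$ and integrating, we obtain $f=0$. So $H$ is symmetric and trace free.

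Now regard $y$ as a function of $x\in\R^3\setminus\{0\}$. It is analytic, nowhere zero, and homogeneous of degree $1/\alpha=d-1$. On a dense set its differential is $H^{-1}$, which is symmetric and satisfies $\sigma_2(H^{-1})=\tr H/\det H=0$. Hence $v=x\cdot y/d$ satisfies $Dv=y$ and $\sigma_2(D^2v)=0$. Since $d>2$, $v$ extends to a $C^2$ function on $\R^3$.

We have $D^2v\,x=(d-1)y\neq0$, so $(\Delta v)^2=|D^2v|^2>0$ away from the origin. Replacing $v$ by $-v$ if necessary, we get $\Delta v>0$.

The critical points of $g$ correspond to the eight rays. There $D^2v$ has rank one, and its range contains $y$, which is parallel to $x$. This gives the stated form of $D^2v$. Elsewhere $D^2v$ is invertible. It has no zero eigenvalue and is not positive definite, and $\Delta v=|D^2v|$ allows at most one negative eigenvalue. Thus its determinant is negative.
\end{proof}

\subsection{The entire solution}

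\begin{proof}[\textbf{Proof of Theorem \ref{thm.example}}]
\emph{Step 1.} Let $\mathcal L=(\Delta v\,\delta_{ij}-v_{ij})\p_{ij}$ be the linearization of $\sigma_2$ at $v$. Differentiating the equation gives $\mathcal Lv_k=0$. The eigenvalues of $D^2v$ satisfy $\lambda_i^2(\sigma_1-\lambda_i)=\lambda_i\sigma_2-\sigma_3=-\sigma_3$. Consequently
\[\mathcal L\big(f(Dv)\big)=-\det D^2v\,(\Delta f)(Dv)\]
for every smooth $f$. With $a=(d-4)/(d-1)\in(0,1)$, we find
\[\mathcal L\big(-|Dv|^{-a}\big)=-a(1-a)|Dv|^{-a-2}\det D^2v.\]
This is nonnegative, and positive off the eight rays. On the rays, Lemma \ref{lem.v} gives
\[\mathcal L\big(-r^{4-d}\big)=2(d-4)r^{2-d}\Delta v>0.\]
So for small $\eta>0$, the negative function
\[h=-|Dv|^{-a}-\eta r^{4-d}\]
satisfies $\mathcal Lh>0$ on $\Sp^2$. It is homogeneous of degree $4-d<0$, and $\mathcal Lh$ is homogeneous of degree zero. Therefore there are $c>0$ and $R_0$ such that, for $r\geq R_0$,
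\[\sigma_2(D^2(v+h))=\mathcal Lh+O(r^{4-2d})\geq c,\qquad\Delta(v+h)>0.\]

\medskip
\emph{Step 2.} Choose $b>0$ with $h\leq-3b$ on $\p B_{R_0}$, and then $R_1>R_0$ with $h>-b$ for $r\geq R_1$. Let $h_0=b(r^2/R_1^2-2)$. Then $h_0>h$ on $\p B_{R_0}$ and $h_0<h$ on $\p B_{R_1}$. Define the continuous negative function
\[\psi=\begin{cases}h_0,&r\leq R_0,\\ \max\{h_0,h\},&R_0\leq r\leq R_1,\\ h,&r\geq R_1.\end{cases}\]
We have $\Delta(v+h_0)>0$ and $\sigma_2(D^2(v+h_0))\geq12b^2/R_1^4$. Fix $0<\mu<\min\{c,12b^2/R_1^4\}$.

By the theorem of Caffarelli, Nirenberg and Spruck \cite{CNS85}, for every $R$ there is $u_R\in C^\infty(\bar B_R)$ with
\[\sigma_2(D^2u_R)=\mu,\quad\Delta u_R>0\quad\text{in }B_R,\qquad u_R=v\quad\text{on }\p B_R.\]
By fact (1), $u_R-v$ has no interior maximum. Neither has $v+\psi-u_R$, since at such a point one of $v+h_0-u_R$ and $v+h-u_R$ would have a local maximum. Hence
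\[v+\psi\leq u_R\leq v\quad\text{in }B_R.\]

The functions $u_R/\sqrt\mu$ solve \eqref{eqn.SLE} with $\Theta=\pi/2$ and are locally uniformly bounded. By fact (2) and the Evans--Krylov and Schauder estimates, a subsequence converges locally smoothly to an entire solution $u$. It satisfies $v+h\leq\sqrt\mu\,u\leq v$ for $r\geq R_1$. The theorem follows, with $v/\sqrt\mu$ in place of $v$.
\end{proof}

\section{Further perspectives}\label{sec.FP}

In higher dimensions the radial energy still controls the density, but our constant is no longer small enough to give flatness. What we can prove is the following.

\begin{theorem}\label{thm.hd}
Let $n\geq3$, and let $u$ be a smooth exterior solution of \eqref{eqn.SLE} with $\Theta=(n-2)\pi/2$. If \eqref{eqn.growth} holds for some $d\geq2$, then $\CD\leq C(n)(d-1)$. If it holds for $d=2$, then $u$ satisfies \eqref{eqn.asym}.
\end{theorem}

\begin{proof}
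\emph{Step 1.} Let $T_k=(\p\sigma_{k+1}/\p u_{ij})$. For $0\leq k\leq n-2$, this matrix is positive definite with trace $(n-k)\sigma_k$, by fact (1). Differentiating the identity
\[V\sin\Big(\sum\arctan\lambda_i-\Theta\Big)=\sigma_{n-1}-\sigma_{n-3}+\cdots\]
with respect to the Hessian, we get $F=T_{n-2}-T_{n-4}+\cdots\leq\sum_{k=0}^{n-2}T_k$.

Fix $t\geq4$, and put $\hat s=(t^2+|y|^2)^{1/2}$ and $U=y/\hat s$. Then $DU=\hat s^{-1}(I-U\otimes U)D^2u$. The relation $T_k=\sigma_kI-T_{k-1}D^2u$ gives
\[\sigma_k(DU)=\hat s^{-k-2}\big(t^2\sigma_k(D^2u)+T_k(y,y)\big)\geq0,\qquad0\leq k\leq n-2.\]
For a test function $\varphi$ supported in $\{r>1\}$ and small $\tau$, a change of variables gives $\int\varphi(x+\tau U)\det(I+\tau DU)\,dx=\int\varphi\,dx$. The coefficient of $\tau^k$, $k\geq1$, yields
\[\int\varphi\,\sigma_k(DU)\,dx=-\sum_{j=1}^k\frac1{j!}\int D^j\varphi[U,\dots,U]\,\sigma_{k-j}(DU)\,dx.\]
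Since $|U|\leq1$, induction on $k$ with nested cutoff functions shows that
\[\int_{t<r<2t}\sigma_k(DU)\,dx\leq C(n)t^{n-k},\qquad0\leq k\leq n-2.\]
On this annulus $t\leq\hat s\leq s$, so
\[\frac{F(x,x)+F(y,y)}{r^2s^n}\leq C(n)\sum_{k=0}^{n-2}t^{k-n}\sigma_k(DU).\]
Summing over dyadic annuli in \eqref{eqn.E}, we obtain $E(R)\leq C(n)\log R+O(1)$. Lemmas \ref{lem.growth} and \ref{lem.lower} give the bound for $\CD$.

\medskip
\emph{Step 2.} If $d=2$, Lemma \ref{lem.growth} and the Hessian estimate bound $|D^2u|$ uniformly on the spheres $\p B_{R_j/2}$. Each pure second derivative $u_{ee}$ is a subsolution of the linearized equation, because the critical level set is convex \cite[Lemma 2.1]{Y06}. By the maximum principle $D^2u$ is bounded above, and it is bounded below since $\Delta u>0$. Fact (3) finishes the proof.
\end{proof}

Two questions remain: the exact growth threshold in dimension three, and the validity of Theorem \ref{thm.main} for $n\geq4$.

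\end{document}
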